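\documentclass[11pt]{amsart}
\usepackage{geometry,amsmath,amssymb,amsthm,enumitem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\setlist[enumerate]{label=\rm(\alph*)}
\newcommand\CC{\mathbb C}
\newcommand\DD{\mathbb D}
\newcommand\EE{\mathbb E}
\newcommand\RR{\mathbb R}
\newcommand\Ca{\mathsf C}
\newcommand\sJ{\mathcal J}
\newcommand\sK{\mathcal K}
\newcommand\sL{\mathcal L}
\newcommand\pc{p_{\mathrm c}}
\newcommand\pd{\partial}
\newcommand\eps{\epsilon}
\DeclareMathOperator\gap{gap}
\DeclareMathOperator\dist{dist}

\title[A finite-size criterion for conformal invariance]{A finite-size criterion for conformal invariance\\ of planar percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}

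\begin{document}

\begin{abstract}
Cardy's formula is shown to be a finite-size property. There exist $\eps>0$ and finitely many polygons such that the following holds for every critical, periodic, independent percolation model in the plane with a rotational symmetry of order at least three. If the crossing probabilities of these polygons are within $\eps$ of Cardy's values on a single large scale, then Cardy's formula holds exactly in the scaling limit, for all domains.

No self-duality is assumed, and the criterion applies to site percolation on the square and hexagonal lattices. In particular, Cardy's formula along one sequence of scales implies the full formula, and the formula has a finite certificate whenever it is true. The criterion is verified for an infinite family of matching pairs with $\pc(G_*)<\frac12<\pc(G)$.

The proof combines a classification of local perturbations with a Ward identity obtained by moving dislocations through the lattice.
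\end{abstract}
\maketitle

\section{Conformal invariance for planar lattices}\label{sec:1}

The critical probability of a planar lattice depends on its local structure, whereas the geometry of its large critical clusters is believed not to. In its best known form (see \cite{LPS}), this belief asserts that crossing probabilities converge to the conformal invariant computed by Cardy \cite{C92}. We are concerned with two questions.
\begin{enumerate}
\item Is Cardy's formula valid in the absence of a symmetry between open and closed sites?
\item Can its validity be recognised from a finite piece of the lattice?
\end{enumerate}

Smirnov \cite{Sm} proved the formula for site percolation on the triangular lattice, and convergence of interfaces to $\mathrm{SLE}_6$ follows \cite{CN}. Some dependent variants of that model are treated in \cite{BCL,CNS,CL}. Proofs have recently been announced for Poisson--Voronoi percolation \cite{OAI} and for bond percolation on $\mathbb Z^2$ (see the introduction of \cite{ARPS}). Each of these models has a symmetry that exchanges the two colours.

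Site percolation on a general periodic plane graph $G$ has no such symmetry. Its dual is site percolation on the \emph{matching graph} $G_*$, obtained by adding all diagonals to all faces, and
\begin{equation}\label{eq:SE}
\pc(G)+\pc(G_*)=1;
\end{equation}
see \cite{GL1,SE}. Grimmett and Li \cite{GL2} proved that $\pc(G_*)<\pc(G)$ precisely when $G_*$ has a doubly-infinite, non-self-touching path that uses a diagonal. By \cite{G24}, this fails essentially only for triangulations. Colour symmetry is thus exceptional.

We work in the following setting. A \emph{tiling} is a locally finite cover of $\CC$ by closed Jordan polygons with disjoint interiors, no point lying in more than three of them. A \emph{model} $P$ is a tiling in which each tile $T$ is coloured black with some probability $p(T)\in[0,1]$ and white otherwise, independently of the others. To obtain site percolation on $G$, join a new site in each face to the vertices of that face, take the dual of the resulting triangulation, and give the facial tiles probability $0$. Giving them probability $1$ yields $G_*$. Bond percolation is obtained by subdividing edges.

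A model is \emph{symmetric} if it is invariant under a non-zero translation and under a rotation about the origin of order $3$, $4$, or $6$. Its \emph{mesh} is the greater of its shortest period and the largest diameter of a tile. It is \emph{critical} if arbitrarily small periodic changes of the $p(T)$ can produce both a model with an infinite black cluster and a model with none.

A \emph{quad} $Q$ is a closed Jordan domain with boundary points $x_1,\dots,x_4$ in anticlockwise order. We write $P(Q)$ for the probability that a black path in $Q$ joins the arc $x_1x_2$ to the arc $x_3x_4$. Map $Q$ conformally onto an equilateral triangle of unit side, with $x_1,x_2,x_3$ sent to the vertices, and let $\Ca(Q)$ be the length of the image of $x_3x_4$. The model \emph{satisfies Cardy's formula} if $P(mQ)\to\Ca(Q)$ as $m\to\infty$ for every quad $Q$.

\begin{theorem}\label{main}
There exist $\eps>0$ and polygonal quads $\Pi_1,\dots,\Pi_n$ with the following property. If $P$ is a critical, symmetric model of mesh at most $\eps$, and
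\begin{equation}\label{eq:test}
|P(\Pi_i)-\Ca(\Pi_i)|<\eps,\qquad i=1,\dots,n,
\end{equation}
then $P$ satisfies Cardy's formula.
\end{theorem}

The constant and the polygons are the same for all models, and nothing is assumed about the microscopic structure of $P$.

\begin{corollary}\label{cor}
Let $P$ be critical site percolation on a periodic plane graph $G$ with a rotational symmetry of order at least $3$, for example the square or hexagonal lattice.
\begin{enumerate}
\item Either $P$ satisfies Cardy's formula, or $\max_i|P(m\Pi_i)-\Ca(\Pi_i)|\ge\eps$ for every large $m$. In particular, if the formula holds along one sequence $m_k\to\infty$, then it holds in full.
\item $P$ satisfies Cardy's formula if and only if there exist rationals $p_-<p_+$ and integers $m,m'\ge(100+\eps^{-1})\,\mathrm{mesh}(P)$ such that: the inequalities \eqref{eq:test} hold for the quads $m\Pi_i$ at both $p_-$ and $p_+$, and the crossing criterion \eqref{eq:fsc} below holds on scale $m'$, for white at $p_-$ and for black at $p_+$.
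\end{enumerate}
\end{corollary}

\begin{proof}
Part (a) is the theorem applied to rescalings of $P$. The conditions in (b) imply $p_-\le\pc\le p_+$, and hence \eqref{eq:test} at $\pc$ by monotonicity. Conversely, under Cardy's formula we may choose $m$, and then $p_\pm$ on either side of $\pc$ by continuity. A suitable $m'$ exists by \eqref{eq:SE} and subcritical exponential decay \cite{AV}.
\end{proof}

The lattices of this class that satisfy Cardy's formula therefore form a recursively enumerable set. For a result of similar flavour in high dimensions, see \cite{BR}.

Next we give lattices for which the criterion can be checked. Let $\Sigma$ be a proper sublattice of the triangular lattice, invariant under rotation by $\pi/3$, and let $G_\Sigma$ be the graph that remains when the sites of $\Sigma$ are deleted. The indices $3$, $4$, and $7$ give the hexagonal, kagome, and $(3^4,6)$ lattices.

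\begin{theorem}\label{holes}
Every $G=G_\Sigma$ satisfies $\pc(G_*)<\frac12<\pc(G)$. For all but finitely many $\Sigma$, critical site percolation on $G$ and on $G_*$ satisfies Cardy's formula.
\end{theorem}

\begin{remark}
The proof uses compactness and gives no explicit value of $\eps$. We have not verified \eqref{eq:test} for the square or the hexagonal lattice, and Cardy's formula for site percolation on those two lattices is not proved here.
\end{remark}

The proof has two parts. The first concerns the effect of a local change of the model on a crossing at distance $r$. The enhancement method of \cite{AG,GL2} compares such effects up to constants, and the ratio limit theorem of \cite{GPS} compares them asymptotically. Since about $r^2$ changes are to be summed, we need an error of order $r^{-2-c}$; this obstacle to universality is discussed by Beffara \cite{Bef}. We show that, in any model that is approximately Cardy, only three modes decay more slowly than this. One is the pivotal mode, of exponent $\frac54$. The other two have exponent $2$ and are removed by averaging over rotations. The argument is a blow-up in the manner of Avellaneda and Lin \cite{AL}, and it uses Cardy's link \cite{C03} between radial SLE and Dyson's Brownian motion.

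The second part uses periodicity. Driving a dislocation across a quad is a sequence of local changes, and its net effect is to deform the quad by one period. This expresses the derivative of a crossing probability through a stress tensor. By the first part, the trace and the antisymmetric part of the tensor behave like multiples of the pivotal mode, and criticality forces them to vanish. Conformal invariance follows. The last implication is familiar in physics \cite{Pol}. Lattice stress tensors appear in \cite{CGS,KC}, and the deformation of a lattice by successive local moves is central to \cite{DKKMO}.

Notation is fixed in Section \ref{sec:2}. Sections \ref{sec:3} and \ref{sec:4} adapt known estimates to general tilings. Local perturbations are classified in Section \ref{sec:5}, and Theorems \ref{main} and \ref{holes} are proved in Sections \ref{sec:6} and \ref{sec:7}.

\section{Notation and basic properties}\label{sec:2}

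\subsection{Crossings}
We write $B(x,r)$ for a closed disc, $A(x;r,R)$ for an annulus, and $\DD$ for the open unit disc. An \emph{arm} is a monochromatic path, and an \emph{interface} is a curve separating black from white. A set is \emph{pivotal} for $Q$ if $Q$ is crossed when the set is painted black, and not when it is painted white. Positive constants $c,C$ may change from line to line.

The distance between two quads is the uniform distance between their corresponding arcs, up to reparametrization. If $Q=\phi([0,a]\times[0,b])$ for a homeomorphism $\phi$ of $\CC$, with crossings from left to right, let $Q^\delta=\phi([-\delta,a+\delta]\times[\delta,b-\delta])$. For $\delta>0$, a crossing of $Q^\delta$ contains a crossing of any quad close enough to $Q$, and this contains a crossing of $Q^{-\delta}$. We refer to this as \emph{sandwiching}. We call $Q$ \emph{smooth} if $\phi$ is a diffeomorphism, and then distance $c\delta$ is close enough.

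By the standard comparison with finitely dependent percolation, there is an absolute $\eps_0>0$ with the following property. Suppose that, in a symmetric model and for some $m$ at least $100$ times the mesh,
\begin{equation}\label{eq:fsc}
\begin{gathered}
\text{the centred $4m\times m$ and $m\times4m$ rectangles are each crossed lengthwise}\\
\text{in a given colour with probability greater than $1-\eps_0$.}
\end{gathered}
\end{equation}
Then this colour percolates and the other does not. The condition is open, so it fails for both colours in a critical model.

Let $\Pi_1,\Pi_2,\dots$ enumerate the polygonal quads with rational vertices and marked points \emph{that do not contain the origin}. A model is \emph{$K$-good at scale $m$} if $|P(m\Pi_i)-\Ca(\Pi_i)|\le1/K$ for $i\le K$. A sequence $(P_k)$ of models is a \emph{Cardy sequence} if its tile diameters tend uniformly to $0$ and $P_k(\Pi_i)\to\Ca(\Pi_i)$ for all $i$. By sandwiching, $P_k\to\Ca$ then holds locally uniformly on quads not containing $0$. It holds on all quads if the models are symmetric with mesh tending to $0$.

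We shall use the box-crossing property in the form
\begin{equation}\label{eq:box}
\text{for each colour, $A(x;s,2s)$ contains a circuit about $x$ with probability at least $c_0$.}
\end{equation}
A sequence with vanishing tile diameters is \emph{regular} if, for each $R$, there is $c_0=c_0(R)>0$ such that, for each $r>0$ and all large $k$, \eqref{eq:box} holds for the annuli in $B(0,R)$ with $s\ge r$. By the Harris inequality, a Cardy sequence is regular with an absolute $c_0$. Likewise, if $K$ is large, a symmetric model of mesh at most $1$ that is $K$-good at scale $s\ge K$ satisfies \eqref{eq:box} for all $x$, with an absolute $c_0$.

\subsection{Marked domains and flows}
For $J\in\{4,6\}$, let $\Theta$ be the set $\{\theta_1<\dots<\theta_J<\theta_1+2\pi\}$, modulo the simultaneous addition of $2\pi$. Write $\gap(\theta)$ for the least distance between two of the angles on the circle, $\bar\theta$ for their mean, and
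\[
h(\theta)=\prod_{i<j}\sin^{1/3}\bigl(\tfrac12(\theta_j-\theta_i)\bigr).
\]
A \emph{$J$-gon} is a pair $(f,\theta)$, where $\theta\in\Theta$ and $f$ is bounded and univalent on $\DD$, with $f(0)=0$ and $\rho:=f'(0)>0$. Its boundary arcs are coloured alternately black and white. A quad with $0$ in its interior is a $4$-gon. We say that $(f_k,\theta_k)$ \emph{converges conformally} if the $f_k$ are uniformly bounded and converge locally uniformly to a univalent limit, and $\theta_k$ converges in $\Theta$. A $J$-gon is \emph{discrete} if it is a Jordan domain made of tiles, and each marked point lies on just one of these tiles.

\emph{Flow $j$} is radial $\mathrm{SLE}_6$ from the $j$th marked point (see \cite{Law}):
\[
d\theta_j=\sqrt6\,dB,\qquad d\theta_i=\cot\bigl(\tfrac12(\theta_i-\theta_j)\bigr)dt\quad(i\ne j),\qquad
\pd_tf=-zf'(z)\frac{e^{i\theta_j}+z}{e^{i\theta_j}-z}.
\]
It is killed when two angles collide. At time $t$ the map is $f\circ\psi$, where $\psi$ is a univalent self-map of $\DD$ with $\psi'(0)=e^{-t}$, whose law does not depend on $f$. Two facts will be used repeatedly.
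\begin{enumerate}[label=\rm(F\arabic*)]
\item A gap adjacent to $\theta_j$ is dominated by a Bessel process of dimension $\frac53$, up to a linear time-change, and the other gaps decrease.
\item Using the identity $\cot a\cot b+\cot b\cot c+\cot c\cot a=1$ for $a+b+c=0$, one finds
\[
\Bigl(3\pd_j^2+\sum_{i\ne j}\cot\bigl(\tfrac12(\theta_i-\theta_j)\bigr)\pd_i\Bigr)h=-\frac{J^2-1}{12}\,h .
\]
\end{enumerate}

\subsection{Sources}
Let $W_r$ be the union of the tiles that meet $B(0,r)$, with holes filled in. A \emph{source of radius $r_0$} in $P$ is a finite signed combination $\mu$, of total mass $0$, of polygonal colourings of $W_{r_0}$. We extend $\mu$ by colouring the other tiles according to $P$, and write $\mu(Q)$ for the signed measure of the crossing event. The basic example is the difference of two models that agree with $P$ outside $W_{r_0}$.

The \emph{pattern} of $W_r$ records which pairs of points of $\pd W_r$ are joined by black paths in $W_r$. For $r\ge r_0$, let $N(r)=N_\mu(r)$ be the total variation of the signed measure induced by $\mu$ on these patterns. The function $N$ is non-increasing, and $N(r)$ does not depend on the model outside $W_r$. A crossing of a quad containing $W_r$ depends on $W_r$ only through its pattern. Therefore, for such quads,
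\begin{align}
|\mu(Q)|&\le N(r)\,P(W_r\text{ is pivotal for }Q),\label{eq:piv}\\
|\mu(Q)-\mu(Q')|&\le N(r)\sup P(\text{exactly one of $Q,Q'$ is crossed}\mid\text{colouring of }W_r).\label{eq:diff}
\end{align}
We write $\mu_x$ for the translate of $\mu$ by a period $x$.

\section{Some consequences of box-crossing}\label{sec:3}

The first lemma is a weak form of the half-plane three-arm estimate.

\begin{lemma}\label{lem:half}
Let $P$ be symmetric of mesh at most $1$, let $r\ge10$, and assume \eqref{eq:box} for $r\le s\le\ell$. For a half-plane $H$ and $x\in\pd H$, the probability that two interfaces cross $H\cap A(x;r,\ell)$ is at most $C(r/\ell)^{1+c}$.
\end{lemma}

\begin{proof}
Assume $\ell\ge100r$. Take about $\ell/(20r)$ translates of the event by periods, with centres spaced about $20r$ apart and within bounded distance of $\pd H$. After changing the radii and centres by bounded amounts, we may enlarge their half-planes to a common one, $H'$, in general position. Let $x_i\in\pd H'$ be the centres, and let $X_i$ count the interface arcs crossing the $i$th half-annulus. It suffices to show that $\sum_iP(X_i\ge2)\le C(r/\ell)^c$.

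Condition on a given curve being one of these arcs. This fixes the colours of the tiles adjoining it, and of no others. A second arc requires an arm made of other tiles, whence $P(X_i\ge2)\le C(r/\ell)^c\,\EE X_i$. Moreover, with conditional probability at least $c_0^2$, each side of the curve is joined to $\pd H'$ within $A(x_i;2r,4r)$ by a path of its own colour. The inward continuation of the interface is then trapped, and it ends on $\pd H'\cap B(x_i,4r)$. The endpoint determines $i$ and the arc. Hence $\sum_i\EE X_i$ is at most $C$ times the mean of the largest number of disjoint interface arcs of diameter $\ell/2$ in $B(x,3\ell)$. This mean is bounded, by \eqref{eq:box} and the BK inequality.
\end{proof}

In the next two lemmas, $(P_k)$ is regular, and constants depend only on $c_0(R)$ for a disc $B(0,R)$ several times as large as the domains. They are absolute for Cardy sequences. The proofs follow ideas of \cite{KS} and \cite{SS}, respectively.

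\begin{lemma}\label{lem:conf}
Let $f_k(\DD)$ be discrete domains that converge conformally, and let $0<s<s'\le\frac14$. For large $k$ and all $z\in\pd\DD$, the probability that an arm crosses $f_k(\DD\cap A(z;s,s'))$ radially is at most $C(s/s')^c$.
\end{lemma}

\begin{proof}
By Beurling's estimate, the diameters of tiles in the coordinate $f_k^{-1}$ tend uniformly to $0$. Separated annuli are therefore independent, and it suffices to obtain the bound $\frac12$ when $s'/s$ is a large constant $M$. Let $d$ and $d'$ be the infimal Euclidean diameters of, respectively, the radial crossings and the curves separating the two circular sides. A separating curve has length at least $d'/2$ in the $d'$-neighbourhood of any radial crossing. The separating curves have extremal length at most $\pi/\log M$, and hence $d'\le Cd/\sqrt{\log M}$. Every radial crossing meets a fixed separating curve of diameter at most $2d'$, and so it crosses a fixed Euclidean annulus with radii $Cd/\sqrt{\log M}$ and $d/4$. Since $d$ is bounded away from $0$ by Beurling's estimate, the claim follows from \eqref{eq:box}.
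\end{proof}

Call two $4$-gons $(f,\theta)$ and $(g,\theta')$ \emph{$s$-close} if $|\theta-\theta'|\le s$ and $|f-g|\le s^4f'(0)$ on $(1-s)\DD$.

\begin{lemma}\label{lem:stab}
Let discrete quads $Q_k,Q_k'$ converge conformally to $(f,\theta)$ and $(g,\theta')$, and let $B=B(0,f'(0)/20)$. The following hold for large $k$.
\begin{enumerate}
\item $B$ is pivotal for $Q_k$ with probability at most $C\gap(\theta)^c$.
\item Suppose the limits are $s$-close and $\gap(\theta)\ge s^{1/4}$. For any fixed colouring of $B$, exactly one of $Q_k,Q_k'$ is crossed with probability at most $Cs^c$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) A pivotal disc is joined by an arm to the shortest arc. Apply Lemma \ref{lem:conf}.

(b) Let $D_k$ be the component of $0$ in the union of the tiles contained in $f((1-2s)\DD)$, marked near the points $f((1-2s)e^{i\theta_j})$. We compare $D_k$ with $Q_k$, measuring distances in the conformal coordinate of $Q_k$. The same argument applies to $Q_k'$, since $g^{-1}\circ f$ is within $Cs^2$ of the identity in $C^1$ on $(1-2s)\DD$, by Koebe's estimates.

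Suppose that $D_k$ has a black crossing and $Q_k$ has none, so that a white path joins the second and fourth arcs of $Q_k$. Let $\pi$ be the black crossing of $D_k$ nearest to its second arc. It is found by revealing only the tiles between it and this arc. By Lemma \ref{lem:conf}, an end of $\pi$ lies within $\sqrt s$ of a marked point with probability at most $Cs^c$. Otherwise, extend $\pi$ to a crosscut of $Q_k$ by two curves of diameter $O(s)$ outside $D_k$. Starting from the fourth arc, the white path must reach one of these two curves through unrevealed tiles. This has conditional probability at most $C(s/\sqrt s)^c$. The other case follows on exchanging colours.
\end{proof}

Along a subsequence, therefore, $P_k(Q_k)\to F(Q)$ whenever discrete quads $Q_k$ converge conformally to $Q$, and $F$ is continuous. By sandwiching, the same holds when arbitrary quads $Q_k$ converge uniformly to a quad $Q$. We may use base points other than $0$. For a Cardy sequence, the limit is then $\Ca(Q)$ for domains that omit the origin.

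Fix an absolute constant $\alpha\in(0,\frac15)$, at most a quarter of the exponents $c$ of the above lemmas for the absolute values of $c_0$ in Section \ref{sec:2}, and set
\[
\gamma=2+\alpha/8 .
\]
Suppose $\mu_k$ is a source in $P_k$, the radii of the $\mu_k$ tend to $0$, and
\begin{equation}\label{eq:growth}
\limsup_{k\to\infty}N_{\mu_k}(r)\le C(1+r^{-\gamma}),\qquad r>0.
\end{equation}
By \eqref{eq:piv}, \eqref{eq:diff}, and Lemma \ref{lem:stab}, $\mu_k(Q_k)\to u(Q)$ along a subsequence, in the same sense as above. For a Cardy sequence,
\begin{align}
|u(f,\theta)|&\le C(1+\rho^{-\gamma})\gap(\theta)^\alpha,\label{eq:u1}\\
|u(f,\theta)-u(g,\theta')|&\le C(1+\rho^{-\gamma})s^\alpha\qquad\text{for $s$-close pairs}.\label{eq:u2}
\end{align}

\section{Exploration}\label{sec:4}

\subsection{Peeling}
To \emph{peel} a discrete $J$-gon at $x_j$ is to reveal and remove the tile containing $x_j$, and to retain the component of the origin. If tiles are small, the discarded set is small in the conformal coordinate. So long as it is small compared with the gap, the new boundary arc, given the colour of the tile, merges with one of the two arcs at $x_j$. The result is a discrete $J$-gon in which $x_j$ has advanced along its interface. When $J=4$, the new quad is crossed if and only if the old one is. Thus $P(\cdot)$ and $\mu(\cdot)$ are martingales under peeling.

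A second procedure is \emph{full peeling from $W_r$ to $W_{r'}$}, where $r'<r$. Reveal everything outside $D=W_r$, so that $\pd D$ is coloured. If a change of colour on $\pd D$ lies on a tile of $D$ not in $W_{r'}$, reveal and remove this tile, retain the component containing $W_{r'}$, and reveal the other components. Repeat for as long as possible. At the end, the colours in $D$ are unbiased, and all changes of colour lie on $\pd W_{r'}$. By induction, each arc of $\pd D$ is joined to the outside of $W_r$ by an arm of its own colour that avoids $D$.

Peel fully from $W_{r/2}$ to $W_{r'}$. Given what is revealed, the pattern of $W_r$ depends only on which black arcs of $\pd D$ are joined in $D$. It is constant if there are at most two arcs, and it is a function of one crossing event if there are four. Consequently, when tile diameters and the radius of $\mu$ are small compared with $r'$,
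\begin{equation}\label{eq:reduce}
N(r)\le2\max_{W_{r'}\subseteq Q\subseteq W_r}|\mu(Q)|+N(r')\,\pi_6(2r',r/2).
\end{equation}
Here the maximum is over discrete quads, and $\pi_J(r,R)$ is the probability that $J$ arms of alternating colours cross $A(0;r,R)$.

\subsection{The limit of peeling}

\begin{lemma}\label{lem:sle}
Let $(P_k)$ be a Cardy sequence, and peel conformally convergent $J$-gons at $x_j$, with time measured by the decrease of $\log\rho$. The process converges in law to flow $j$, up to the time at which the gap falls to $\eps$, for all but countably many $\eps>0$.
\end{lemma}

\begin{proof}
We use the martingale method of \cite[Sect.\ 3.3]{LSW}. Each step removes a hull of diameter $o(1)$ at $e^{i\theta_j}$. Hence, up to errors $o(1)$, the map and the other angles obey the Loewner equations driven by $\theta_j$. Fix a small $\sigma$, and divide the process into \emph{blocks}. A block ends when its duration $T$ reaches $\sigma^2$ or the increment $\Delta$ of $\theta_j$ reaches $\pm\sigma$. By Skorokhod embedding, as in \cite{LSW}, it suffices to show that, for large $k$ and given the past,
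\begin{equation}\label{eq:key}
\EE\Delta=O(\sigma^3),\qquad\EE(\Delta^2-6T)=O(\sigma^3).
\end{equation}

In the coordinate at the start of a block, consider the quad $\DD\cap B(e^{i\theta_j},\frac12)$, marked at $e^{i\theta_j}$ and at three points of its inner arc. The crossing probability of its discrete approximation is a martingale during the block. This quad omits the origin. By Section \ref{sec:3} and compactness, the martingale is uniformly within $o(1)$ of the value of $\Ca$.

By Loewner's equation and the formulae for its change of coordinates \cite[Sect.\ 4.6]{Law}, the increment of $\Ca$ over the block is $A\Delta+B\Delta^2+B'T+O(\sigma^3)$. Here $A\ne0$ and $2B$ are the first two derivatives of $\Ca$ in the marked point. Since $\Ca$ is a martingale for radial $\mathrm{SLE}_6$, by locality, we have $B'=-6B$. In a half-plane coordinate, the derivative of $\Ca$ in a marked point $w$ is proportional to $\prod_i|y_i-w|^{-2/3}$, where the $y_i$ are the other three. Thus $B/A$ varies with the $y_i$, and two choices of them give \eqref{eq:key}.
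\end{proof}

The next lemma is a form of Schramm's principle \cite{Sch}.

\begin{lemma}\label{lem:schramm}
If the limit $F$ of a regular sequence is conformally invariant, then $F=\Ca$.
\end{lemma}

\begin{proof}
We have $F=g(\Ca)$, where $g$ is continuous and non-decreasing, and $g(0+)=0$, $g(1-)=1$ by \eqref{eq:box}. View $F$ and $\Ca$ as functions of $\theta$. Peel for one block at $\theta_1=0$, and let $k\to\infty$ along a subsequence. By the martingale property, $F(0,y)=\EE F(0,Y)$, where
\[
Y_i=y_i-\Delta+T\cot(y_i/2)+O(\sigma^3)
\]
locally in $C^1$. Integrate against a test function of $y$, change variables, and expand the test function. Divide by $|\EE\Delta|+\EE\Delta^2+\EE T$, which is at least $\sigma^2$, and let $\sigma\to0$. This gives $(a,b,b')\ne0$ such that, as distributions,
\[
a\,\pd_1F+b\,\pd_1^2F+b'\sum_{i>1}\cot\bigl(\tfrac12(\theta_i-\theta_1)\bigr)\pd_iF=0 .
\]
The function $\Ca$ solves this equation with coefficients $(0,3,1)$, so that
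\[
b\,g''(\Ca)(\pd_1\Ca)^2+g'(\Ca)\bigl[a\,\pd_1\Ca+(b-3b')\pd_1^2\Ca\bigr]=0 .
\]
Since $g'\ne0$, the bracket divided by $(\pd_1\Ca)^2$ is constant on some level set of $\Ca$. A level set is a M\"obius orbit, and on it $(|\pd_1\Ca|,\pd_1^2\Ca)$ takes all values in $(0,\infty)\times\RR$. Hence $a=0$ and $b=3b'\ne0$, and so $g''=0$.
\end{proof}

\begin{lemma}\label{lem:arms}
In a Cardy sequence, $\limsup_k\pi_J(r,1)\le Cr^{(J^2-1)/12}$ for $J=4,6$, with $C$ absolute.
\end{lemma}

\begin{proof}
Peel fully from $W_{1/2}$ to $W_{1/4}$. The number of arcs of $\pd D$ has a uniformly exponential tail, by the BK inequality. On the arm event, $J$ of these arcs, of alternating colours, are joined to $B(0,r)$ by arms in $D$. By a union bound over the choice of $J$ marked points, it suffices to bound the probability that each arc of a given $J$-gon is joined to $B(0,r)$ in its own colour.

This event is inherited under peeling. If the gap falls to $\eps$ while $\rho\ge100r$, its conditional probability is at most $C\eps^c$. Call a \emph{round} the running of flows $1,\dots,J$ in turn, each for unit time. By Lemma \ref{lem:sle}, it is enough to show that $n$ rounds are survived with probability at most $Cq^n$, where $q=e^{-J(J^2-1)/12}$.

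By (F2), the probability of surviving $m$ rounds and ending with gap at least $\eps$ is at most $C_\eps q^m$. By (F1), we may fix $\eps$ so that, from any state with gap less than $\eps$, the next round is survived with probability at most $q/2$. Decomposing according to the last round that starts with gap at least $\eps$, we obtain the bound $(q/2)^n+\sum_{m<n}C_\eps q^m(q/2)^{n-m-1}\le Cq^n$.
\end{proof}

\section{Local perturbations}\label{sec:5}

\subsection{A Liouville theorem}
For $a\in\CC$ and $b\in\RR$, define a function on $4$-gons by
\[
u_{a,b}(f,\theta)=h(\theta)\Bigl(b\rho^{-5/4}+\rho^{-2}\operatorname{Re}\bigl(ae^{2i\bar\theta}\bigr)\Bigr).
\]

\begin{theorem}\label{liouville}
Let $(P_k)$ be a Cardy sequence, and let $\mu_k$ be sources with vanishing radii that satisfy \eqref{eq:growth}. Every subsequential limit $u$ has the form $u_{a,b}$.
\end{theorem}

\begin{proof}
Set $u=0$ after killing. By Lemma \ref{lem:sle} and \eqref{eq:u1}, the martingale property of $\mu_k$ passes to the limit, so that $u$ is a martingale for each of the four flows. Fix an arbitrary upper bound for $\rho$, so that $|u|\le C\rho^{-\gamma}$.

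\smallskip\noindent
\textbf{Stage I.} \emph{For some $m$, $u$ depends on $f$ only through its first $m$ Taylor coefficients.}

Run flow $1$ for time $t$, and then flows $2,3,4$ for time $2$ each. Let $\psi$ be the resulting self-map of $\DD$, and $\eps=\psi'(0)$. We claim that, for $\eps\le r\le\frac12$,
\begin{equation}\label{eq:five}
\Pr\bigl(\text{survival, and }\psi(\DD)\not\subseteq B(0,r)\bigr)\le C(\eps/r)^2 .
\end{equation}
To see this, realise the flows in $\DD$ as a limit of peelings on the triangular lattice, by Smirnov's theorem and Lemma \ref{lem:sle}. Since $e^2>4$, Koebe's theorem shows that each of the four interfaces reaches $B(0,C\eps)$. They divide $A(0;C\eps,r)$ into four sectors, each containing an arm. If the remaining domain crosses one of the sectors, then that sector contains two disjoint arms. On the triangular lattice, five disjoint arms, not all of one colour, have probability at most $C(\eps/r)^2$ (see \cite{KSZ} and \cite[Sect.\ 5]{Nol}). This proves \eqref{eq:five}.

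Suppose $f-g=O(z^{m+1})$, and take $r=\eps^{\alpha/16}$. If $\psi(\DD)\subseteq B(0,r)$, then $f\circ\psi$ and $g\circ\psi$ are $s$-close with $s=C(r^{m+1}/\eps)^{1/4}$. In any case they are $s$-close with $s=(\eps/r)^{1/2}$ if $m$ is large, because $|\psi|\le\eps/s^2=r$ on $(1-s)\DD$. By the martingale property and \eqref{eq:u2},
\[
|u(f,\theta)-u(g,\theta)|\le C\eps^{-\gamma}\Bigl[(r^{m+1}/\eps)^{\alpha/4}+(\eps/r)^{2+\alpha/2}\Bigr].
\]
Now $(1-\alpha/16)(2+\alpha/2)>\gamma$. For a large $m$ depending only on $\alpha$, the right side tends to $0$ as $t\to\infty$.

\smallskip\noindent
\textbf{Stage II.} \emph{The function $u$ is smooth in these coefficients and in $\theta$.}

Let $\sJ\subset(0,\infty)\times\CC^{m-1}$ be the set of coefficient vectors $(a_1,\dots,a_m)$ of bounded univalent maps. It is open, as is seen by considering $f+\sum_n\eps_nf^n$. It also contains the coefficients of any univalent $f$ that omits a disc, with centre $w$ say. Indeed, $f+\sum_n\eps_n(f/(f-w))^n$ is univalent for small $\eps_n$. Hence some univalent $g$ has coefficients $a_nr^{-n}$ with $r<1$, and $g(rz)$ is bounded.

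Flow $j$ induces a diffusion on $\sJ\times\Theta$ with generator
\[
\sL_j=3\pd_j^2+\sum_{i\ne j}\cot\bigl(\tfrac12(\theta_i-\theta_j)\bigr)\pd_i+V(\theta_j),
\]
where $V(\theta_j)$ is the linear vector field $f\mapsto-zf'(z)\bigl(1+2\sum_{n\ge1}e^{-in\theta_j}z^n\bigr)$ modulo $z^{m+1}$. Being continuous and a martingale, $u$ satisfies $\sL_ju=0$ as a distribution. The derivatives of $V(\theta_1)$ in $\theta_1$ span the directions $a_2,\dots,a_m$, and $\sum_jV(\theta_j)$ has a non-zero $a_1$-component. By H\"ormander's theorem \cite{Hor}, $\sL=\sum_j\sL_j$ is hypoelliptic. Thus $u$ is smooth. By the closed graph theorem, its gradient on a compact set is bounded by a multiple of its supremum on a neighbourhood of that set.

By It\^o's formula and \eqref{eq:u1}, $u$ is a martingale for the \emph{joint flow}, which has generator $\sL$ and is killed at collisions. Under this flow $\rho$ decreases as $e^{-4t}$, and every gap is dominated by a Bessel process of dimension $\frac53$.

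Let $S_t$ be the killed semigroup of the angles under the joint flow. By (F2), $S_t(hv)=e^{-5t}hS^*_tv$, where $S^*_t$ is the semigroup of the circular Dyson motion
\[
d\theta_j=\sqrt6\,dB_j+2\sum_{i\ne j}\cot\bigl(\tfrac12(\theta_j-\theta_i)\bigr)dt .
\]
This motion has no collisions \cite{CeL}, and it is reversible for $h^4d\theta$. The mean $\bar\theta$ is a Brownian motion independent of the gaps, and $e^{in\bar\theta}$ has eigenvalue $-3n^2/4$. The drift is minus the gradient of a potential with Hessian $\sum_{i<j}(v_i-v_j)^2/\sin^2\bigl(\frac12(\theta_j-\theta_i)\bigr)$, which is at least $4|v|^2$ when $\sum_jv_j=0$. The motion of the gaps therefore has spectral gap at least $4$. We conclude that, on $L^2(h^2d\theta)$,
\begin{equation}\label{eq:spec}
\|S_t\|=e^{-5t},\qquad\|S_tv\|\le e^{-9t}\|v\|\quad\text{if }v\perp he^{in\bar\theta}\text{ for }|n|\le2 .
\end{equation}

\smallskip\noindent
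\textbf{Stage III.} \emph{The function $u$ depends only on $\rho$ and $\theta$.}

Write $\hat f=(1,a_2/a_1,\dots,a_m/a_1)$. Univalent maps have bounded normalized coefficients, and so
\begin{equation}\label{eq:contract}
|\widehat{f\circ\psi}-\widehat{g\circ\psi}|\le C_m\psi'(0)\,|\hat f-\hat g| .
\end{equation}
Let $\omega(\delta)$ be the supremum of $\rho^\gamma|u(f,\theta)-u(g,\theta)|$ over all pairs with $f'(0)=g'(0)=\rho$ and $|\hat f-\hat g|\le\delta$. It is finite. Run flow $1$ for unit time, and then the joint flow for a fixed time $T$, where $\eps:=e^{-1-4T}\le1/C_m$.

For each $\eta>0$ there is a compact $\sK\subset\sJ\times\Theta$ such that, from any initial state, the probability of surviving with $(\widehat{f\circ\psi},\theta)\notin\sK$ is at most $\eta$. Consider first the coefficients. The hull of flow $1$ has non-empty interior a.s.\ \cite{RS}, and its law is fixed up to rotation. Given the hull, the possible values of $\widehat{f\circ\psi}$, over all univalent $f$, all rotations, and all continuations, lie in a compact subset of $\sJ$ by Stage II. Consider next the angles. The probability of surviving the joint flow with final gap less than $s$ is continuous in its starting point, vanishes at $\pd\Theta$, and decreases to $0$ with $s$. It does so uniformly by Dini's theorem.

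The operator $\sL$ commutes with dilations. By the gradient bound and \eqref{eq:contract},
\[
\omega(\delta)\le\eps^{-\gamma}\bigl(C_\sK\,\delta+\eta\,\omega(\delta)\bigr).
\]
Taking $\eta=\eps^\gamma/2$, we find $\omega(\delta)\le C\delta$. Now run the joint flow for a long time $t$. If $f'(0)=g'(0)$, then
\[
|u(f,\theta)-u(g,\theta)|\le Ce^{4\gamma t}e^{-4t}(S_t1)(\theta).
\]
Since $4\gamma<9$, the right side tends to $0$ in $L^2(h^2d\theta)$, by \eqref{eq:spec}.

\smallskip\noindent
\textbf{Stage IV.} We now have $u(\rho,\cdot)=S_t\,u(\rho e^{-4t},\cdot)$. By \eqref{eq:spec} and $4\gamma<9$ again, $u(\rho,\cdot)$ lies in the span of the functions $he^{in\bar\theta}$ with $|n|\le2$. The $n$th coefficient is a multiple of $\rho^{-5/4-3n^2/16}$. Finally, a crossing event is unchanged when the marked points are relabelled by two places. This adds $\pi$ to $\bar\theta$, so the terms $n=\pm1$ are absent.
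\end{proof}

\subsection{A three-circle inequality}
Let $Q_0$ be the unit square centred at $0$.

\begin{proposition}\label{circles}
For $\beta\in(2,\gamma]$ there exists $C_1=C_1(\beta)$ with the following property. Let $\delta>0$, let $\sK$ be a compact family of quads with $0$ in their interiors, and let $K$ be large enough. Let $P$ be $K$-good at all scales in $[r_0,r_1]$, with tiles of diameter at most $r_0$, and let $\mu$ be a source of radius $r_0$.
\begin{enumerate}
\item For $r_0\le r\le r_1$, we have $r^\beta N(r)\le C_1\max\{r_0^\beta N(r_0),\,r_1^\beta N(r_1)\}$.
\item Suppose $r_1\ge Kr_0$ and $r_1^\beta N(r_1)>r_0^\beta N(r_0)$. There exist $a,b$ with $|a|+|b|\ge1/C_1$ such that $|\mu(r_1Q)/N(r_1)-u_{a,b}(Q)|\le\delta$ for $Q\in\sK$.
\item If, in addition to the assumptions of {\rm(b)}, $P$ and $\mu$ are invariant under a rotation of order $3$, $4$, or $6$, then $\mu(r_1Q_0)\ne0$.
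\end{enumerate}
\end{proposition}

\begin{proof}
We first make an observation. Suppose that $N_{\mu_k}(1)=1$ in Theorem \ref{liouville}, with constant $C$ in \eqref{eq:growth}. By Lemma \ref{lem:arms} and $\gamma<\frac{35}{12}$, the last term of \eqref{eq:reduce} is eventually less than $\frac12$ for $r=1$ and some $r'=r'(C)$. Thus $|\mu_k(Q_k)|\ge\frac14$ for some discrete quads between $W_{r'}$ and $W_1$. Their gaps are bounded below, by \eqref{eq:piv} and Lemma \ref{lem:conf}, so a subsequence converges conformally. Hence $|a|+|b|\ge c(C)>0$.

(a) Suppose the inequality fails with $C_1=K=k$, for every $k$. Rescale so that $r^\beta N(r)$ is within a factor $2$ of its supremum at $r=1$, and normalize so that $N(1)=1$. Since $N$ is non-increasing, $r_0\to0$. We obtain a Cardy sequence and a limit $u=u_{a,b}\ne0$. If $r_1\to\infty$, then $|u|\le C\rho^{-\beta}$ for all $\rho$. If $r_1$ is bounded along a subsequence, then $N(r_1)\to0$, and $u$ vanishes for large $\rho$. Both are impossible, since $\beta>2$.

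(b, c) Take counterexamples with $K\to\infty$, normalized so that $r_1=1=N(r_1)$. By (a), \eqref{eq:growth} holds with a constant depending only on $\beta$. Theorem \ref{liouville} and the observation give (b), after increasing $C_1$. Rotation through $\varphi$ adds $\varphi$ to $\bar\theta$. In the case of (c), therefore, $a=0$ and $u(Q_0)\ne0$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec:6}

Call a symmetric model \emph{normalized} if its tiles have diameter at most $1$ and it has a period of length $1$. It is then invariant under a square or triangular lattice $\Gamma=\mathbb Ze_1+\mathbb Ze_2$, with unit vectors $e_1,e_2$, which is preserved by the rotation.

\begin{theorem}\label{rigid}
There exists $K$ with the following property. Let $P_k$ be critical normalized models, $K$-good at all scales in $[K,R_k]$, where $R_k\to\infty$. Then $P_k(R_kQ)\to\Ca(Q)$ for every quad $Q$.
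\end{theorem}

\begin{proof}[Proof of Theorem \ref{main} (assuming Theorem \ref{rigid})]
If the theorem is false, there is a Cardy sequence of critical symmetric models $P_k$, with mesh tending to $0$, none of which satisfies Cardy's formula. After rescaling by factors tending to $1$, they are normalized. They are $K$-good on $[K,A]$ for any fixed $A$ and large $k$.

Let $R_k$ be the supremum of the $R$ such that $P_k$ is $K$-good on $[K,R]$, so that $R_k\to\infty$. If $R_k$ is finite infinitely often, apply Theorem \ref{rigid} at scale $R_k/2$. It shows that $P_k$ is eventually $K$-good on $[R_k/2,2R_k]$, a contradiction. Therefore some $P_k$ is $K$-good on $[K,\infty)$. By Theorem \ref{rigid} for the constant sequence, this model satisfies Cardy's formula, again a contradiction.
\end{proof}

We prove Theorem \ref{rigid} in the remainder of the section. The index $k$ is suppressed, and we pass freely to subsequences. A rotation of a $K$-good normalized model is $K'$-good, where $K'\to\infty$ with $K$. We may thus assume that $e_1,e_2$ and the order of the rotation are fixed. By the Harris inequality, the models rescaled by $R$ form a regular sequence, and we set
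\[
F(Q)=\lim P(RQ).
\]
This function is continuous and translation-invariant, and $0<F<1$ on large rectangles. Fix $2<\gamma_1<\gamma_2<\gamma$, and let $w=R^{\alpha/6}$.

\subsection{Seams and dislocations}
Write $z=z_1e_1+z_2e_2$, and let $\chi(s)=\min\{1,\max\{0,s/2\}\}$. For $i,j\in\{1,2\}$, the pull-back of $P$ under the homeomorphism $z\mapsto z+\chi(z_j)e_i$ agrees with $P$ outside a strip about the line $z_j=0$. We call this a \emph{seam} of type $(i,j)$. For $y\in\Gamma$, let
\[
\Psi_{y,i}(z)=z+\min\{\chi(z_1-y_1),\chi(z_2-y_2)\}\,e_i .
\]
This homeomorphism translates the quadrant with corner $y$ by $e_i$. The pull-back of $P$ under it has a \emph{bent seam}, consisting of seams of types $(i,1)$ and $(i,2)$ along the two rays from $y$.

A \emph{defective model} uses a straight or bent seam along a sub-arc of its line only, and uses $P$ elsewhere. Within a fixed distance of each end of the sub-arc, and of the corner, the tiles are replaced by a single white tile, called a \emph{core}. There are at most three cores. A \emph{move} is a change to a model within a disc of bounded radius, such as the advance of a core by one period.

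Away from its cores, a defective model is locally a bounded distortion of $P$. On a large multiple of a fixed polygonal quad that avoids the cores, the local maps combine into a single homeomorphism with bounded displacement. Hence, by sandwiching and compactness, for each $K'$ there exists $L$ such that the following holds when $K$ is large.
\begin{equation}\label{eq:defgood}
\begin{gathered}
\text{Seen from any point $x$, a defective model is $K'$-good at each scale $m\in[K,R]$}\\
\text{for which $A(x;m/L,Lm)$ meets no core.}
\end{gathered}
\end{equation}
A core at $x$ is allowed. It is for this reason that the $\Pi_i$ avoid the origin.

\begin{lemma}\label{lem:infl}
Let $Q$ be smooth, let $Q'$ be a quad within distance $Cw$ of $RQ$, and let $w\le r\le R'\le R$. In $P$ or in a defective model, and given any colouring outside $B(x,R')$, the disc $B(x,r)$ is pivotal for $Q'$ with probability at most
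\[
C\,\frac r\ell\Bigl(\frac r{R'}\Bigr)^\alpha,\qquad\text{where }\ell=\min\{R',\,r+\dist(x,\text{\rm corners of }RQ)\}.
\]
The constant is locally uniform in $Q$, and is absolute for rectangles with sides at least $1$.
\end{lemma}

\begin{proof}
A pivotal disc is joined to each of the four arcs by an arm of the colour of that arc. Let $d=\min\{\ell,\,r+\dist(x,\pd(RQ))\}$. Up to constant factors in the radii, there are four alternating arms from $r$ to $d$, three alternating arms in $Q'$ from $d$ to $\ell$, and one arm from $\ell$ to $R'$.

Divide these ranges into annuli of a large fixed ratio $M$. Discard the boundedly many annuli that are near a core or near the ends of a range. In the first range, each remaining annulus costs at most $CM^{-5/4}$, by \eqref{eq:defgood}, Lemma \ref{lem:arms}, and compactness. In the second, the part of $Q'$ in an annulus lies in a half-plane whose boundary passes within a constant times the inner radius of the centre. The half-annulus is a bounded distortion of a region of $P$, so it costs at most $CM^{-1-2\alpha}$ by Lemma \ref{lem:half}. The third range is handled by \eqref{eq:box}. The product is at most $C(r/\ell)^{1+\alpha}(\ell/R')^\alpha$.
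\end{proof}

Write $I_r(x)$ for the probability that $B(x,r)$ is pivotal. Summing the above bound over $x\in\Gamma$, we have for $w\le r\le R$ that
\begin{equation}\label{eq:sums}
\sum_{\dist(x,\pd(RQ))\le2r}I_r(x)\le Cr^2(r/R)^{\alpha/2},\qquad\sum_xI_r(x)\le CR^2(r/R)^{1+\alpha},
\end{equation}
even if the defective model depends on $x$. The sum of $I_w(x)$ along a line is $O(w^{1+\alpha}R^{-\alpha}\log R)=o(1)$. Since a seam may be retracted by successive moves, we deduce the following for each fixed $\eta>0$.
\begin{equation}\label{eq:invis}
\begin{gathered}
\text{Given any colouring of $B(x,\eta R)$, deleting the part of a seam outside $B(x,2\eta R)$}\\
\text{changes the probability of crossing $Q'$ by $o(1)$, uniformly.}
\end{gathered}
\end{equation}

Let $j'$ be the index other than $j$. Consider the seam of type $(i,j)$ along the half-line $z_{j'}\le0$; its core is a dislocation at the origin. Let $\tau^{ij}$ be the source, in this defective model, given by the change of law when the core advances by $e_{j'}$. Set
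\[
Z=\max\Bigl\{R^{-2},\ \max_{i,j}N_{\tau^{ij}}(R)\Bigr\},\qquad\kappa=\lim\frac1{ZR^2}\in[0,1].
\]
We have $N_{\tau^{ij}}\le2$ and $ZR^{\gamma_1}\to\infty$. By \eqref{eq:defgood} and Proposition \ref{circles}(a), for large $k$,
\begin{equation}\label{eq:tau}
N_{\tau^{ij}}(r)\le C_1Z(R/r)^{\gamma_1},\qquad K\le r\le R .
\end{equation}
By Section \ref{sec:3}, we may define $\Lambda^{ij}(Q)=\lim\tau^{ij}(RQ)/Z$ for quads with $0$ in their interiors. For a real-linear map $X$ with matrix $(X_{ij})$ in the basis $e_1,e_2$, let $\Lambda^X=\sum X_{ij}\Lambda^{ij}$.

Let $dx=dx_1\,dx_2$. By \eqref{eq:piv}, \eqref{eq:sums}, and \eqref{eq:tau}, for smooth $Q$,
\begin{equation}\label{eq:layer}
\int_{x\in Q:\ \dist(x,\pd Q)\le\eta}|\Lambda^{ij}(Q-x)|\,dx\le C\eta^{\alpha/4}.
\end{equation}
Here $C$ is absolute when $Q$ is a unit square.

\subsection{The Ward identity}

\begin{proposition}\label{ward}
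Let $\phi_t$ be the flow of a smooth, compactly supported, time-dependent vector field $\xi_t$, and let $Q$ be smooth. Then
\begin{equation}\label{eq:ward}
\kappa\bigl[F(\phi_1Q)-F(Q)\bigr]=\int_0^1\!\!\int_{\phi_tQ}\Lambda^{D\xi_t(x)}(\phi_tQ-x)\,dx\,dt .
\end{equation}
\end{proposition}

\begin{proof}
\textbf{Stage I: one quadrant.} Let $Q'$ be within distance $Cw$ of $RQ$, and let $y\in\Gamma\cap B(0,CR)$. The number $P(\Psi_{y,i}Q')$ is the probability of crossing $Q'$ in the model with the bent seam. We construct that model from $P$ by moves. Create a core at $y$, extend the two rays in turn, one period at a time, until they are far from $Q'$, and finally remove the core at $y$. Thus $P(\Psi_{y,i}Q')-P(Q')$ is the sum of the effects of moves at the points $x$ of the rays. Within distance $c|x-y|$ of $x$, the move at $x$ is the translate $\tau_x^{ij}$.

Let $d=\min\{|x-y|,\dist(x,\pd(RQ))\}$. We bound the effects for which $d\le\eta R$, averaged over $y$. For a given $x$ there are $O(R)$ corners $y$ whose rays contain $x$, and $O(r)$ of these are within distance $r$ of $x$. By \eqref{eq:sums}, for $r\ge w$, the average over $y$ of $\sum_{x:d\le r}I_r(x)$ is therefore at most $Cr^2(r/R)^{\alpha/2}/R$.

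A move with $d\le Cw$ has effect at most $I_{Cw}(x)$. These moves contribute $o(1/R)=o(ZR)$. A move with $d>Cw$ has no effect if $x\notin RQ$, and otherwise its effect is at most $CZ(R/d)^\gamma I_d(x)$, by \eqref{eq:piv} and \eqref{eq:tau}. Summing over dyadic ranges of $d\le\eta R$ gives at most $CZR\eta^{\alpha/4}$.

If $d>\eta R$ and $x\in RQ$, the effect of the move is $Z[\Lambda^{ij}(Q-x/R)+o(1)]$. Indeed, by \eqref{eq:invis} and \eqref{eq:tau}, the distant parts of the seam alter it by $o(Z)$. All these estimates are uniform in $Q'$, which may therefore depend on $y$. Applied to $\Psi_{y,i}^{-1}Q'$, they show that $\Psi_{y,i}^{-1}$ has the opposite effect, with the same errors.

\smallskip\noindent
\textbf{Stage II: a random quadrant.} Fix $t$, write $\xi=\xi_t=\xi^1e_1+\xi^2e_2$, and let $A$ be a large constant. In one \emph{step}, choose $(y,i)$ with probability $|\pd_1\pd_2\xi^i(y/R)|/(AR^2)$, and apply $\Psi_{y,i}^{\pm1}$ according to the sign of this derivative. With the remaining probability do nothing. Summing over $y$, we see that the mean displacement of a point $z$ is $\xi(z/R)/A+O(1/R)$.

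The sum of $\pd_1\pd_2\xi^i(y/R)$ over the corners $y$ whose ray of type $(i,j)$ contains $x$ is $R\,\pd_j\xi^i(x/R)+O(1)$. By Stage I and \eqref{eq:layer}, on letting $\eta\to0$, the mean change of $P(Q')$ in one step is
\begin{equation}\label{eq:step}
\frac{ZR}A\Bigl[\int_Q\Lambda^{D\xi(x)}(Q-x)\,dx+o(1)\Bigr].
\end{equation}
This holds uniformly in $t$ and $Q'$, and locally uniformly in the smooth quad $Q$.

\smallskip\noindent
\textbf{Stage III: integration.} Start from $R\phi_t(Q^\delta)$, and make $n=\lfloor w\rfloor$ independent steps. The quad stays within $O(w)$ of its initial position, so \eqref{eq:step} applies to each step.

With probability $1-O(R^{-2})$, every point $z\in B(0,CR)$ is displaced by $n\xi_t(z/R)/A+O(n^{2/3})$. To see this, cover the disc by discs of radius $Cn$. Since $n^2/R\to0$, with the stated probability each of them meets at most $\sqrt n$ of the chosen seams. The other steps act on it by translations, to which we apply Hoeffding's inequality.

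On this event, by sandwiching, the final quad is at least as likely to be crossed as $R\phi_{t'}(Q^{\delta'})$, where $t'=t+n/(AR)$ and $\delta'=\delta+Cn^{2/3}/R$. Take means, and add the resulting inequalities over $\lfloor AR/n\rfloor$ successive groups of steps, starting from $t=\delta=0$. The final value of $\delta$ is $O(n^{-1/3})$, and so
\[
F(\phi_1Q)-F(Q)+o(1)\le ZR^2\Bigl[\int_0^1\!\!\int_{\phi_tQ}\Lambda^{D\xi_t(x)}(\phi_tQ-x)\,dx\,dt+o(1)\Bigr].
\]
The reverse inequality follows by decreasing $\delta$ instead. Divide by $ZR^2\ge1$.
\end{proof}

\begin{lemma}\label{lem:kappa}
If $K$ is large, then $\kappa>0$.
\end{lemma}

\begin{proof}
Suppose $\kappa=0$. Then $Z=N_{\tau^{ij}}(R)$ for some $i,j$. By Proposition \ref{circles}(b), $\Lambda^{ij}$ is within $\delta$ of some $u_{a,b}$ on $\sK$, where $|a|+|b|\ge1/C_1$. By \eqref{eq:ward} for a locally linear field and short times, $\int_Q\Lambda^{ij}(Q-x)\,dx=0$ for each square $Q=e^{i\varphi}Q_0$.

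By the Schwarz--Christoffel formula, the map onto $Q-x$ has derivative $\rho\prod_j(1-ze^{-i\theta_j})^{-1/2}$. Its fourth side therefore has direction $\bar\theta-\pi/2$. Thus $\bar\theta$ equals $\varphi$ plus a constant, and it does not depend on $x$. It follows that, for some $\varphi\in\{0,\frac\pi3,\frac{2\pi}3\}$, the integral of $u_{a,b}(Q-x)$ over $\{\dist(x,\pd Q)\ge\eta\}$ has modulus at least $c(|a|+|b|)$, with $c$ independent of $\eta\le\frac14$. We obtain a contradiction from \eqref{eq:layer} by choosing first $\eta$, then $\delta$ and $\sK$, and finally $K$.
\end{proof}

Let $\mathcal R$ be the cyclic group generated by the rotational symmetry of $P$. Identify $X\in\CC$ with the map $z\mapsto Xz$, which commutes with rotations, and set
\[
\bar\Lambda^X(Q)=\frac1{|\mathcal R|}\sum_{g\in\mathcal R}\Lambda^X(gQ).
\]
Since $F$ is $\mathcal R$-invariant, we may average \eqref{eq:ward} over the rotated quads and fields. Hence \emph{\eqref{eq:ward} holds with $\bar\Lambda$ in place of $\Lambda$ whenever $\xi_t$ is holomorphic on $\phi_tQ$.}

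\subsection{The use of criticality}

\begin{lemma}\label{lem:sign}
Let $X\in\CC$, and suppose $\bar\Lambda^X$ does not vanish on all smooth quads. There exists $\lambda_*\ne0$ such that, for every rectangle $Q$ with sides at least $10$,
\[
\lambda_*\int_Q\bar\Lambda^X(Q-x)\,dx\ge F(Q)(1-F(Q)).
\]
\end{lemma}

\begin{proof}
Cut the seams of the $\tau^{ij}$ at length $s$, so that they become sources of radius $2s$ in $P$ itself. Let $\mu$ be the $\mathcal R$-average of the resulting $\sum X_{ij}\tau^{ij}$. By \eqref{eq:invis} and \eqref{eq:tau}, we may let $s/R\to0$ so slowly that $\mu(RQ)/Z\to\bar\Lambda^X(Q)$, locally uniformly on smooth quads. Also $N_\mu(2s)\le CZ(R/s)^{\gamma_1}$, so that $s^{\gamma_2}N_\mu(2s)=o(ZR^{\gamma_2})$. Since $\bar\Lambda^X\ne0$, Proposition \ref{circles}(a) with $\beta=\gamma_2$ shows that $N_\mu(R)/Z$ is bounded away from $0$. It shows further that
\begin{equation}\label{eq:double}
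N_\mu(r)\le C_1(r'/r)^{\gamma_2}N_\mu(r'),\qquad\eta R\le r\le r'\le R,
\end{equation}
for each fixed $\eta>0$ and large $k$. By part (c), $\mu(RQ_0)\ne0$.

We compare $\mu$ with a positive source. Let $r=\zeta R$, where $\zeta\le1/K$ is a small constant. Let $\nu$ be the colouring of $W_r$ in black minus its colouring in white. Choose $\lambda$ so that $e=\nu-\lambda\mu$ satisfies $e(RQ_0)=0$. This source is $\mathcal R$-invariant. By parts (c) and (a) of Proposition \ref{circles} with $\beta=\gamma$,
\[
N_e(d)\le C_1(r/d)^\gamma N_e(r),\qquad r\le d\le R.
\]
Together with \eqref{eq:double}, this shows that $v=|\lambda|N_\mu(r)$ satisfies
\[
v\le C_1M^{\gamma_2}|\lambda|N_\mu(Mr)\le C_1M^{\gamma_2}\bigl(2+C_1M^{-\gamma}(2+v)\bigr),\qquad1\le M\le1/\zeta .
\]
Take $M$ to be a large absolute constant. Since $\gamma>\gamma_2$, we obtain $v\le C$, independently of $\zeta$. Therefore
\begin{equation}\label{eq:e}
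N_e(d)\le C(r/d)^\gamma\quad(r\le d\le R),\qquad|\lambda|N_\mu(d)\le C(r/d)^\gamma\quad(\eta R\le d\le r).
\end{equation}

Now let $Q$ be a rectangle as in the statement, and put $S(d)=d^{-2}\sum_{x\in\Gamma}I_d(x)$ for the quad $RQ$. We claim that, with absolute constants,
\begin{equation}\label{eq:ES}
P(RQ)(1-P(RQ))\le CS(R),\qquad S(R)\le CS(r).
\end{equation}
The first is the Efron--Stein inequality for blocks of diameter comparable to $R$. For the second, condition on the colours outside $B(x,3R)$. Suppose $RQ$ is crossed when $B(x,R)$ is painted black, and $A(x;R,2R)$ contains a black circuit. Then $RQ$ is crossed without the painting, and the corresponding statement holds for white. By the Harris inequality, the conditional variance of the crossing event has mean at least $cI_R(x)$. By the Efron--Stein inequality, this mean is at most $Cr^{-2}\sum_{|y-x|\le4R}I_r(y)$. Summing over $x$ proves \eqref{eq:ES}.

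By Lemma \ref{lem:infl} with $R'=R/2$, the sum of $I_d(x)$ over the points within $2d$ of $\pd(RQ)$ is at most $Cd^2(d/R)^{\alpha/2}S(R)$. Apply \eqref{eq:piv} and \eqref{eq:e} at each $x$, on the scale of its distance from $\pd(RQ)$, or on scale $R$ if that is smaller. Use $\lambda\mu_x=\nu_x-e_x$ when this distance exceeds $2r$, and note that $\nu_x(RQ)\ge I_r(x)$. With $d$ running over dyadic scales,
\begin{align*}
\lambda\sum_{\substack{x\in\Gamma\cap RQ\\\dist(x,\pd(RQ))\ge2\eta R}}\mu_x(RQ)&\ge r^2S(r)-CS(R)\sum_{d\le R}(r/d)^\gamma d^2(d/R)^{\alpha/2}\\
&\ge r^2\bigl[S(r)-C\zeta^{\gamma-2}S(R)\bigr].
\end{align*}
By \eqref{eq:ES}, we may fix $\zeta$, independently of $Q$ and $\eta$, so that the right side is at least $cR^2P(RQ)(1-P(RQ))$. The number $\lambda Z$ does not depend on $Q$, and it is bounded since $|\lambda|\le C/N_\mu(R)$. Let $k\to\infty$ along a subsequence on which it converges, and then let $\eta\to0$. The limit of $\lambda Z$ is non-zero because $0<F(Q)<1$.
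\end{proof}

\begin{proof}[Proof of Theorem \ref{rigid}]
Let $X\in\{1,i\}$, and suppose $\bar\Lambda^X$ does not vanish on smooth quads. Apply the averaged form of \eqref{eq:ward} to a field equal to $Xz$ on a large disc. By Lemmas \ref{lem:kappa} and \ref{lem:sign}, for every rectangle $Q$ with sides at least $10$, the function $g(t)=F(e^{tX}Q)$ satisfies
\[
\kappa\lambda_*\,g'(t)\ge g(t)(1-g(t))>0,\qquad t\ge0.
\]
If $X=i$, this is impossible because $g$ is periodic. If $X=1$, then either $g(t)\to1$ for all these rectangles, or $g(t)\to0$ for all of them. In either case $P_k$ satisfies \eqref{eq:fsc} for one colour when $k$ is large, contrary to criticality.

Hence $\bar\Lambda^X=0$ on smooth quads, for all $X\in\CC$. Since $\kappa>0$, the identity \eqref{eq:ward} shows that $F(\phi_1Q)=F(Q)$ whenever $\xi_t$ is holomorphic on $\phi_tQ$. Let $Q$ be a rectangle centred at $0$, and let $\psi$ be univalent on a neighbourhood of $Q$, with $\psi(0)=0$. The maps $\psi(tz)/t$ join $\psi$ to a similarity, and this is joined to the identity through similarities. The corresponding vector fields extend smoothly with compact support, so $F(\psi Q)=F(Q)$. Translates of such quads $\psi Q$ are dense, and $F$ is continuous. Therefore $F$ is conformally invariant, and $F=\Ca$ by Lemma \ref{lem:schramm}. This identifies every subsequential limit.
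\end{proof}

\section{Proof of Theorem \ref{holes}}\label{sec:7}

Take a line of the triangular lattice through a site of $\Sigma$, and pass over each deleted site by a diagonal of the surrounding hexagon. This is a doubly-infinite, non-self-touching path of $G_*$. By \cite[Thm 1.2]{GL2}, $\pc(G_*)<\pc(G)$, and the first claim follows from \eqref{eq:SE}.

Consider any sequence of distinct sublattices $\Sigma$, with shortest vectors of length $n\to\infty$. Let $p=\pc(G_\Sigma)>\frac12$. Let $P'$ be the model on the hexagonal tiling with all probabilities equal to $p$, and let $P$ be obtained from it by making the tiles of $\Sigma$ white. Thus $P$ is critical site percolation on $G_\Sigma$, and it is symmetric with mesh $n$.

Let $\Pi$ be a fixed polygonal quad. The quad $n\Pi$ meets a bounded number of tiles of $\Sigma$. If one of them is pivotal, there is a white arm from its neighbourhood to distance $cn$. This has probability $o(1)$, because $p\ge\frac12$. Hence $P(n\Pi)-P'(n\Pi)\to0$.

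Let $L(p)$ be the characteristic length of site percolation on the triangular lattice. We use two consequences of Kesten's near-critical theory (see \cite{K87,Nol,NW}). First, on scales that are large multiples of $L(p)$, rectangles of a given shape are crossed in black with probability close to $1$, uniformly in $p>\frac12$. Secondly, if $L(p)/n\to\infty$, then crossing probabilities on scale $n$ differ by $o(1)$ from their values at $p=\frac12$.

Since \eqref{eq:fsc} fails for $P$ on every scale $An$ with $A\ge100$, the first fact gives $L(p)/n\to\infty$. By the second fact and Smirnov's theorem, $P(n\Pi)\to\Ca(\Pi)$. Apply this to the quads $\eps^{-1}\Pi_i$. For large $n$, the model $P$ rescaled to have mesh $\eps$ satisfies \eqref{eq:test}, and so it satisfies Cardy's formula by Theorem \ref{main}.

Finally, by \eqref{eq:SE}, the white tiles of $P$ form critical site percolation on $G_*$. Cardy's formula for this model follows by planar duality and sandwiching.\qed

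\end{document}
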